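\documentclass[12pt]{article}
\usepackage{amsmath, amssymb, amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\field}{\Bbbk}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\mideal}{\mathfrak{m}}
\newcommand{\sel}[1]{\langle #1\rangle}

\title{Intersection homology in Stanley--Reisner rings of complexes with arbitrary singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
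We show that the intersection homology of a triangulated pseudomanifold, in every perversity, occurs inside a single Artinian reduction of its Stanley--Reisner ring. This is the quotient by $\theta_1,\theta_2^2,\theta_3^4,\ldots$ for generic linear forms $\theta_i$, and the perversity is encoded in the binary digits of the degree. We compute the Hilbert function of this reduction for every simplicial complex, and that of its Gorenstein quotient for every orientable normal pseudomanifold. The same method gives a generalized lower bound theorem for all normal pseudomanifolds, Macaulay inequalities when the singularities are isolated, and the middle-dimensional case of equality for manifolds.
\end{abstract}

\section{Introduction}

The face enumeration of manifolds depends on knowing where homology is located in an Artinian reduction of the Stanley--Reisner ring. Schenzel (\cite{Sc}) computed the Hilbert function of such a reduction from the face numbers and Betti numbers. Novik and Swartz found the cohomology groups in its socle (\cite{NS1}) and proved that dividing them out leaves a Gorenstein ring (\cite{NS2}). Combined with Lefschetz theorems (\cite{Ad, PP, APP, KX}), these facts give the generalized lower bound inequalities and the Macaulay inequalities for manifolds (\cite{NS3, MN2}).

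Much less is available for singular spaces. Miller, Novik, and Swartz (\cite{MNS}) and Novik and Swartz (\cite{NS4}) treated complexes with homologically isolated singularities. Sawaske (\cite{Sa}) allowed generically isolated singularities and used two linear parameters followed by quadratic ones. His formula for the Hilbert function contains terms for which he had no topological description. In all of these formulas the singular set is finite. For a general pseudomanifold the natural replacement for homology is the intersection homology of Goresky and MacPherson (\cite{GM1}). Kalai (\cite{Ka}) posed the problem of identifying these groups by algebraic shifting, which studies a face ring through generic linear forms.

In this paper we find all of the intersection homology groups using generic linear forms, and we extend the theorems of Schenzel and of Novik and Swartz with no restriction on the singular set. Let $\Delta$ be a $(d-1)$-dimensional simplicial complex, let $\field$ be an infinite field, and let $R=\field[\Delta]$. Choose generic linear forms $\theta_1,\ldots,\theta_d$ and set
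\[
\xi_i=\theta_i^{2^{i-1}},\qquad
\Sigma_t=\frac{\big((\xi_i:i\ne t)R:_R\xi_t\big)+\xi R}{\xi R}\ \subseteq\ R/\xi R.
\]
Every integer from $0$ to $2^d-1$ equals $m(S):=\sum_{i\in S}2^{i-1}$ for a unique subset $S$ of $[d]=\{1,\ldots,d\}$. To a perversity $p=(p_2,\ldots,p_{d-1})$ we attach an ordering $w_1,\ldots,w_d$ of $[d]$. First list the elements of
\[
\{d,d-1\}\cup\{d-c:\ 2\le c\le d-2,\ p_{c+1}=p_c\}
\]
in decreasing order, and then list the remaining elements in increasing order.

\begin{theorem}\label{IHThm}
Let $\Delta$ be a $(d-1)$-dimensional pseudomanifold, let $p$ be a perversity, and let $0\le i\le d-2$. If $S=\{w_1,\ldots,w_{i+1}\}$ and $t=w_{i+2}$, then
\[
(\Sigma_t)_{m(S)}\cong \widetilde{IH}{}^{\,p}_i(\Delta;\field)^*.
\]
\end{theorem}

The left side involves neither a stratification nor a subdivision of $\Delta$. Intersection homology also determines the size of the whole reduction. Define integers $\kappa_s(m)$ by
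\[
\sum_m\kappa_s(m)\lambda^m=\Big(\frac{\lambda}{1-\lambda}\Big)^s\prod_{i=1}^d\big(1-\lambda^{2^{i-1}}\big).
\]
In Section \ref{prelim} we define a number $\chi_S(\sigma)$ for each face $\sigma$ of an arbitrary complex. For a normal pseudomanifold it is a truncated Euler characteristic of the intersection homology of the link of $\sigma$, in a perversity determined by $S$. Let $S^\sharp$ be $S$ together with the largest element of $[d]\smallsetminus S$, if there is one.

\begin{theorem}\label{HilbThm}
For every $(d-1)$-dimensional simplicial complex $\Delta$ and every $S\subseteq[d]$, with $m=m(S)$,
\[
\dim_\field(R/\xi R)_m=\sum_{\sigma\in\Delta}\kappa_{|\sigma|}(m)\,\chi_S(\sigma).
\]
If $\Delta$ is an orientable normal pseudomanifold, then the Gorenstein quotient of $R/\xi R$ has dimension $\sum_{\sigma\in\Delta}\kappa_{|\sigma|}(m)\,\chi_{S^\sharp}(\sigma)$ in degree $m$.
\end{theorem}

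Our last theorem applies the same method to linear parameters. Take homology over $\FF_2$, and let $\Delta$ be a normal pseudomanifold. For $b\ge1$, consider the cap product with the fundamental class of a link,
\[
H^b(\lk\sigma)\longrightarrow \tilde H_{d-|\sigma|-1-b}(\lk\sigma).
\]
Let $\gamma_b(\sigma)$ be its rank and let $\alpha_b(\sigma)$ be the dimension of its target. Writing $s=|\sigma|$, define
\[
\tilde g_r=g_r-\sum_{\sigma\in\Delta,\ s\le r-2}\binom{d+1-s}{r-s}
\Big(\gamma_{r-1-s}(\sigma)-\sum_{b=1}^{r-2-s}(-1)^{r-s-b}\alpha_b(\sigma)\Big).
\]
Only singular faces contribute to the sum. For a manifold, $\tilde g_r$ is the usual number $g_r-\binom{d+1}{r}(\beta_{r-1}-\beta_{r-2}+\cdots\pm\beta_1)$.

\begin{theorem}\label{GLBT}
Let $\Delta$ be a $(d-1)$-dimensional normal pseudomanifold and let $2\le r\le d/2$.
\begin{enumerate}
\item[(a)] We have $\tilde g_r\ge0$.
\item[(b)] If $\Delta$ has isolated singularities, then $(1,g_1,\tilde g_2,\ldots,\tilde g_{\lfloor d/2\rfloor})$ is an $M$-sequence.
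\item[(c)] If $\tilde g_r=0$, then $\Delta$ is the mod $2$ boundary of a pure $d$-dimensional complex with the same $(d-r)$-skeleton. If $\Delta$ is a homology manifold, then $\tilde g_r=0$ if and only if $\Delta$ is $(r-1)$-stacked.
\end{enumerate}
\end{theorem}

For $r=2$ the inequality and its case of equality are due to Murai (\cite{Mu}). Murai and Nevo (\cite{MN2}) proved (b) for manifolds whose links have the weak Lefschetz property, and they proved (c) for these manifolds when $r<d/2$. Their local-to-global argument fails when $r=d/2$. That case was settled for $d=4$ by Bagchi and is posed as a question in \cite[Section 4.7]{KN}; part (c) answers it over $\FF_2$. The proof of Theorem \ref{GLBT} relies on the Lefschetz theorem in characteristic two. The first two theorems hold in every characteristic.

Several of our tools come from elsewhere. Yanagawa (\cite{Ya}) related squarefree modules to sheaves, and our truncation of $R$ is a finite version of Deligne's construction (\cite{GM2}); see also \cite{Vy} for perverse sheaves on simplicial complexes. The colon modules $\Sigma_t$ were studied for Buchsbaum rings by Goto (\cite{Go}). Rank-selected subcomplexes are known to compute the Koszul homology of a barycentric subdivision with respect to its colored parameters (see \cite{AR}). Our main observation is that generic parameters of rapidly growing degrees imitate rank selection on the undivided complex, closely enough to detect intersection homology.

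Section \ref{prelim} collects definitions and the results that we quote. Section \ref{calc} develops the truncation and compares Koszul complexes with rank selection. Theorems \ref{IHThm} and \ref{HilbThm} are proved in Section \ref{results}, and Theorem \ref{GLBT} in Section \ref{enum}. Some remaining questions appear in Section \ref{comments}.

\section{Preliminaries}\label{prelim}

We refer to \cite{St} and \cite{BH} for background on Stanley--Reisner rings.

\subsection{Combinatorics and topology}

Throughout, $\Delta$ is a $(d-1)$-dimensional complex on the vertex set $V$, and (co)homology has coefficients in $\field$. The empty set counts as a face. When a face $\sigma$ is under discussion, $s$ denotes its cardinality. We write $\lk\sigma$ and $\st\sigma$ for its link and closed star, and $g_i=h_i-h_{i-1}$.

A \textbf{pseudomanifold} is a pure complex in which every face of size $d-1$ lies in exactly two facets. It is \textbf{normal} if the link of every face of size at most $d-2$ is connected. Links in a normal pseudomanifold are again normal pseudomanifolds. A normal pseudomanifold is \textbf{orientable} if $\tilde H_{d-1}(\Delta)\neq0$, which is automatic in characteristic two. It has \textbf{isolated singularities} if its vertex links are homology manifolds. A closed homology $(d-1)$-manifold is \textbf{$(r-1)$-stacked} if it is the boundary of a homology $d$-manifold with the same $(d-r)$-skeleton.

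Let $S$ be a finite set of positive integers, and put $S_{\le s}=S\cap[s]$ and $S_{>s}=S\smallsetminus[s]$. Let $\Delta\sel S$ be the order complex of the faces of $\Delta$ whose cardinalities lie in $S$. For a positive integer $t\notin S$, define
\[
H(\Delta;S,t)=\im\Big(\tilde H^{|S|-1}(\Delta\sel{S\cup\{t\}})\to\tilde H^{|S|-1}(\Delta\sel S)\Big).
\]
The pair $(S,t)$ is \textbf{admissible} if $S_{\le t-1}$ is either empty or all of $[t-1]$. The pairs in Theorem \ref{IHThm} are admissible.

A \textbf{perversity} is a sequence with $p_2=0$ and $p_{c+1}-p_c\in\{0,1\}$. For $S=\{w_1,\ldots,w_{i+1}\}$ and $2\le c\le d-1$, the number $|S_{\le d-c}|-1$ is the integer of $[-1,d-1-c]$ closest to $i-c+p_c$. This says that $\Delta\sel S$ is the basic set $Q_i^p$ of \cite[Section 3]{GM1}. It is proved there that $IH_i^p$ is the image of $H_i(Q^p_i)\to H_i(Q^p_{i+1})$, by deformation retractions that apply to any coefficients. We use the dual statement, in which the tilde indicates reduction in degree $0$.

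\begin{theorem}[Goresky--MacPherson]\label{GM}
For $\Delta,p,i,S,t$ as in Theorem \ref{IHThm}, we have $H(\Delta;S,t)\cong\widetilde{IH}{}^{\,p}_i(\Delta)^*$.
\end{theorem}

The groups $H(\Delta;S,t)$ make sense for all complexes. If $S=\{s_1>\cdots>s_e\}$ and $-1\le b\le e-2$, put
\[
\beta_S^b(\Delta)=\dim_\field H(\Delta;\{s_1,\ldots,s_{b+1}\},s_{b+2}).
\]
For a face $\sigma$, let $S/\sigma=\{i-s:i\in S_{>s}\}$, and define
\begin{equation}\label{chi}
\chi_S(\sigma)=1+\sum_{b=-1}^{|S_{>s}|-2}(-1)^b\beta^b_{S/\sigma}(\lk\sigma).
\end{equation}

\subsection{The connection to algebra}

Let $A=\field[x_v:v\in V]$, let $\mideal$ be its irrelevant ideal, and write $x_\sigma=\prod_{v\in\sigma}x_v$. A \textbf{diagram} $F$ consists of bounded cochain complexes $F_\sigma$ of finite-dimensional vector spaces, one for each $\sigma\subseteq V$, with compatible maps $F_\sigma\to F_\tau$ for $\sigma\subseteq\tau$. We call $F_\sigma$ the \textbf{stalk} at $\sigma$, and we require it to be acyclic when $\sigma\notin\Delta$. We identify $F$ with the complex of squarefree $A$-modules $\bigoplus_{a\in\mathbb N^V}F_{\operatorname{supp}a}$, on which the variables act through the given maps.

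Thus $R$ has stalk $\field$ at every face. The module $\field[\sigma]=A/(x_v:v\notin\sigma)$ has stalk $\field$ at the subsets of $\sigma$, and $\field[\sigma]^\circ=x_\sigma\field[\sigma]$ has a nonzero stalk only at $\sigma$. Let $P_\sigma$ be the Koszul resolution of $\field[\sigma]^\circ$ by the free modules $x_\tau A$ with $\tau\supseteq\sigma$. The \textbf{costalk} of $F$ at $\sigma$ is the complex $F^\sigma=\Hom(P_\sigma,F)$ of maps of multidegree zero. It is the total complex of the stalks $F_\tau$ for $\tau\supseteq\sigma$, with the degrees of $F_\tau$ raised by $|\tau|-s$. The following facts are immediate.
\begin{itemize}
\item $H^c(R^\sigma)=\tilde H^{c-1}(\lk\sigma)$.
\item The costalk of $\field[\sigma]$ is $\field$ at $\sigma$ and is acyclic elsewhere.
\item If $F_\tau$ is acyclic for all $\tau\supsetneq\sigma$, then $F^\sigma\to F_\sigma$ is a quasi-isomorphism.
\end{itemize}

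For a sequence $y$ of $\nu$ forms, we place the Koszul complex $K(y)$ in degrees $-\nu,\ldots,0$ and write $H^i(y;F)=H^i(K(y)\otimes_AF)$. In particular, $H^0(y;R)=R/yR$.

The \textbf{dualizing complex} is the diagram $\omega$ with $\omega^b=\bigoplus_{\tau\in\Delta,\,|\tau|=d-b}\field[\tau]$ and with the simplicial boundary as its differential (\cite[Theorem 5.7.3]{BH}). For a face $\sigma$,
\begin{equation}\label{omega}
H^b(\omega_\sigma)=\tilde H_{d-s-1-b}(\lk\sigma),\qquad H^c(\omega^\sigma)=0\ \text{ for }c\ne d-s.
\end{equation}
Up to a shift by $d$, the complex $\omega$ is quasi-isomorphic to the graded dual of the \v Cech complex of $R$. If $R/yR$ has finite length, then tensoring $K(y)\otimes R$ with the \v Cech complex does not change its cohomology. The self-duality of $K(y)$ therefore gives isomorphisms of graded modules
\begin{equation}\label{duality}
H^i(y;\omega)\cong\Hom_\field\big(H^{d-\nu-i}(y;R),\field\big)\big(-\textstyle\sum_j\deg y_j\big).
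\end{equation}
In particular, $H^i(y;\omega)=0$ for $i<d-\nu$.

Suppose that $\Delta$ is an orientable normal pseudomanifold. Its fundamental cycle defines a map $R\to\omega$. By (\ref{omega}) and normality, the mapping cone $C$ satisfies
\begin{equation}\label{cone}
H^b(C_\sigma)=0\quad\text{unless }1\le b\le d-s-2.
\end{equation}
If $y$ is a homogeneous system of parameters, then (\ref{duality}) shows that $R/yR$ has top degree $\sum_j\deg y_j$ and is one-dimensional there. The image $\mu$ of $1$ in $H^0(y;\omega)$ is a nonzero functional on that top component. The \textbf{Gorenstein quotient} of $R/yR$ is $R/\operatorname{Ann}\mu\cong R\mu$. Equivalently, it is the image of $H^0(y;R)\to H^0(y;\omega)$.

The next result was proved for spheres in \cite{PP} and for pseudomanifolds in \cite{APP}; see also \cite[Section 4]{KX}. It is used only in Section \ref{enum}.

\begin{theorem}[Adiprasito--Papadakis--Petrotou]\label{Lef}
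Let $\Delta$ be a normal pseudomanifold and let $\field$ have characteristic two. Let $\theta_1,\ldots,\theta_d,\ell$ be linear forms whose coefficients are algebraically independent over $\FF_2$. Then, for $i\le d/2$, multiplication by $\ell^{d-2i}$ is a bijection from degree $i$ to degree $d-i$ of the Gorenstein quotient of $R/(\theta_1,\ldots,\theta_d)R$.
\end{theorem}

\section{Auxiliary calculations}\label{calc}

\subsection{Filtrations and truncation}

A \textbf{test functor} assigns to a diagram $F$ the total complex of a fixed finite complex of direct sums of stalks of $F$, whose maps are linear combinations of the structure maps. Such a functor preserves exact sequences, cones, and quasi-isomorphisms. Each graded piece of $K(y)\otimes F$ is an example.

\begin{lemma}\label{filt}
Let $\Phi$ be a test functor and let $F$ be a diagram.
\begin{enumerate}
\item[(a)] There is a spectral sequence from $\bigoplus_{\sigma\in\Delta}H^*(F_\sigma)\otimes H^*\Phi(\field[\sigma]^\circ)$ to $H^*\Phi(F)$ whose differentials strictly increase $|\sigma|$.
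\item[(b)] If $H^*(F^\sigma)\otimes H^*\Phi(\field[\sigma])$ vanishes in total degree $i$ for every $\sigma\in\Delta$, then $H^i\Phi(F)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), filter $F$ by the subdiagrams that retain the stalks at sets of size at least $a$, for $a\ge0$.

For (b), we induct on the number of faces in a subcomplex $\Delta'$ outside of which all stalks are acyclic. If $\Delta'$ has no faces, then $F$ is acyclic. Otherwise let $\sigma$ be a maximal face of $\Delta'$, so that $F^\sigma\simeq F_\sigma$. The structure maps define a map $F\to F_\sigma\otimes\field[\sigma]$. Let $G$ be its cone shifted by $-1$. The stalks of $G$ are acyclic outside $\Delta'\smallsetminus\{\sigma\}$. Its costalk at $\sigma$ is acyclic, and its other costalks are quasi-isomorphic to those of $F$. Hence both outer terms of the exact sequence
\[
H^i\Phi(G)\to H^i\Phi(F)\to H^i\big(F_\sigma\otimes\Phi(\field[\sigma])\big)
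\]
vanish.
\end{proof}

We refer to the terms in (a) and (b) as the \emph{stalk contributions} and the \emph{costalk contributions} to $\Phi(F)$.

\begin{construction}\label{trunc}
Let $E$ be a graded subspace of $H^*(F^\sigma)$. A choice of representing cocycles gives a map $E\otimes P_\sigma\to F$, and we say that its cone $F'\supseteq F$ is obtained by \textbf{killing} $E$. Then $H^*(F'^\sigma)=H^*(F^\sigma)/E$, and the cohomology of the costalk at $\tau$ is unchanged unless $\tau\subseteq\sigma$. The stalks of $F'/F$ are acyclic except at $\sigma$, where the cohomology in degree $b$ is $E^{b+1}$. By (\ref{omega}), a map $F\to\omega$ extends to $F'$ whenever $E$ lies in degrees less than $d-s$.

Now let $q:\{0,\ldots,d\}\to\ZZ$ be any function. Start with $R$ and visit the faces of $\Delta$ in order of decreasing size. At $\sigma$, kill the space $E_\sigma$ of all cohomology classes of the current costalk in degrees at most $q(s)+1$. We call the final diagram $I\supseteq R$ a \textbf{$q$-truncation}. It satisfies
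\begin{equation}\label{axioms}
H^b((I/R)_\sigma)=0\ \text{ for }b>q(s),\qquad H^c(I^\sigma)=0\ \text{ for }c<q(s)+2.
\end{equation}
Moreover, $H^b((I/R)_\sigma)=E_\sigma^{b+1}$. Descending induction on $s$ shows that $E_\sigma$ lies in nonnegative degrees.
\end{construction}

\subsection{Koszul complexes and rank selection}

A test functor $\Phi$ has \textbf{type $S$} if the following conditions hold for every face $\sigma$.
\begin{itemize}
\item Both $\Phi(\field[\sigma]^\circ)$ and $\Phi(\field[\sigma])$ have cohomology only in degree $|S_{\le s}|$. For the module $\field=\field[\emptyset]$, this cohomology is one-dimensional.
\item If $s\ge1$ and $S_{\le s}=\emptyset$, then $\Phi(\field[\sigma]^\circ)$ is acyclic.
\item If $s\ge1$ and $S_{\le s}=[s]$, then $\Phi(\field[\sigma])$ is acyclic.
\end{itemize}

We need two examples. For $S\subseteq[d]$, let $\Psi_S(F)$ be $(K(\xi)\otimes F)_{m(S)}$ with cohomological degrees raised by $|S|$. Next, let $\Phi_S(F)$ be the total complex with one copy of $F_{\sigma_a}$, raised by $a$, for each chain $\emptyset=\sigma_0\subsetneq\sigma_1\subsetneq\cdots\subsetneq\sigma_a$ with $|\sigma_1|,\ldots,|\sigma_a|\in S$. Its differential inserts a set into a chain, with the usual signs. Then $H^i\Phi_S(R)=\tilde H^{i-1}(\Delta\sel S)$.

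\begin{lemma}\label{type}
Both $\Psi_S$ and $\Phi_S$ have type $S$.
\end{lemma}

\begin{proof}
By genericity, $\xi_1,\ldots,\xi_s$ is a regular sequence on $\field[\sigma]$. The quotient $M$ lives in degrees $0,\ldots,2^s-1-s$. For $i>s$ the form $\xi_i$ has degree at least $2^s$, so it annihilates $M$. Thus
\[
H^*(\xi;\field[\sigma])=\bigoplus_{T\subseteq[d]\smallsetminus[s]}Me_T,
\]
where the Koszul basis element $e_T$ has internal degree $m(T)$ and cohomological degree $-|T|$. The same holds for $\field[\sigma]^\circ$ with $M(-s)$ in place of $M$, and $M(-s)$ lives in degrees $s,\ldots,2^s-1$.

Each $m(T)$ is divisible by $2^s$. So in both cases internal degree $m(S)$ involves only $T=S_{>s}$, with a coefficient of degree $m(S_{\le s})$. The resulting cohomological degree in $\Psi_S$ is $|S|-|T|=|S_{\le s}|$. The two acyclicity statements hold because $M(-s)_0=0$ and $M_{2^s-1}=0$ when $s\ge1$.

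The complex $\Phi_S(\field[\sigma])$ is the shifted reduced cochain complex of a rank selection of the Boolean lattice on $\sigma$. That rank selection is Cohen--Macaulay of dimension $|S_{\le s}|-1$, and it is a cone if $s\in S$. For $s\ge1$, the complex $\Phi_S(\field[\sigma]^\circ)$ is zero if $s\notin S$, and otherwise it is $\Phi_{S\smallsetminus\{s\}}(\field[\sigma])$ raised by one.
\end{proof}

With Lemma \ref{filt}(a), this calculation also shows that $R/\xi R$ vanishes in degrees $2^d$ and higher. Theorem \ref{HilbThm} therefore describes its entire Hilbert function.

For $t\notin S$, restriction of cochains gives a natural map $\Phi_{S\cup\{t\}}\to\Phi_S$. Contraction against $e_t$, with a suitable sign, gives a natural map $\Psi_{S\cup\{t\}}\to\Psi_S$. Both are quasi-isomorphisms on $\field$. The two families of functors generally have different cohomology on $R$, but the next lemma shows that certain images agree.

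\begin{lemma}\label{compare}
Let $(S,t)$ be admissible and put $j=|S|$. Suppose that $q(s)=|S_{>s}|-2$ for $s\ge t$, and that for $1\le s<t$,
\[
q(s)\ge j-1\ \text{ if }S_{\le t-1}=\emptyset,\qquad q(s)\le j-2-s\ \text{ if }S_{\le t-1}=[t-1].
\]
Let $J\supseteq R$ be a diagram that satisfies (\ref{axioms}) at all nonempty faces and for which $(J/R)_\emptyset$ is acyclic. Let $\Phi'\to\Phi$ be a natural map of test functors of types $S\cup\{t\}$ and $S$ that is a quasi-isomorphism on $\field$. Then
\[
\im\big(H^j\Phi'(R)\to H^j\Phi(R)\big)\cong H^j(J^\emptyset).
\]
\end{lemma}

\begin{proof}
Let $J'$ be obtained from $J$ by killing all of $E=H^*(J^\emptyset)$. We claim that
\begin{equation}\label{four}
H^j\Phi'(J/R)=H^{j-1}\Phi(J/R)=0,\qquad H^j\Phi'(J')=H^{j-1}\Phi(J')=0.
\end{equation}
We apply Lemma \ref{filt}, using stalk contributions for $J/R$ and costalk contributions for $J'$. The empty face contributes nothing. There are three cases for a nonempty face.
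\begin{itemize}
\item If $s\ge t$, then $q(s)+|S_{\le s}|=j-2$. The stalk contributions lie in degrees at most $j-2$ for $\Phi$ and at most $j-1$ for $\Phi'$. The costalk contributions lie in degrees at least $j$ for $\Phi$ and at least $j+1$ for $\Phi'$.
\item If $s<t$ and $S_{\le s}=\emptyset$, then the stalk contributions vanish. The costalk contributions lie in degrees at least $q(s)+2\ge j+1$.
\item If $s<t$ and $S_{\le s}=[s]$, then the costalk contributions vanish. The stalk contributions lie in degrees at most $q(s)+s\le j-2$.
\end{itemize}
This proves (\ref{four}). The maps $R\to J\leftarrow E\otimes P_\emptyset$ give a commutative diagram
\[
\begin{array}{ccccc}
H^j\Phi'(R)&\longrightarrow&H^j\Phi'(J)&\longleftarrow&E^j\\
\downarrow&&\downarrow&&\downarrow{\scriptstyle\cong}\\
H^j\Phi(R)&\longrightarrow&H^j\Phi(J)&\longleftarrow&E^j.
\end{array}
\]
By (\ref{four}), both upper horizontal maps are surjective and both lower ones are injective. The three vertical maps therefore have isomorphic images.
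\end{proof}

\section{Results}\label{results}

\subsection{Colon modules}

Theorem \ref{IHThm} follows from Theorem \ref{GM} and the next statement.

\begin{theorem}\label{colon}
Let $\Delta$ be any $(d-1)$-dimensional complex, and let $(S,t)$ be admissible with $S\cup\{t\}\subseteq[d]$. Then $(\Sigma_t)_{m(S)}\cong H(\Delta;S,t)$.
\end{theorem}

\begin{proof}
Put $j=|S|$. We have $H^j\Psi_S(R)=(R/\xi R)_{m(S)}$. A class in $H^j\Psi_{S\cup\{t\}}(R)$ is represented by a relation $\sum_iu_i\xi_i=0$ in $R$ with $\deg u_t=m(S)$, and contraction sends it to $\pm u_t$. So the image of $H^j\Psi_{S\cup\{t\}}(R)\to H^j\Psi_S(R)$ is $(\Sigma_t)_{m(S)}$. The corresponding image for $\Phi_{S\cup\{t\}}\to\Phi_S$ is $H(\Delta;S,t)$.

Choose $q$ as in Lemma \ref{compare}, and obtain $J$ by stopping Construction \ref{trunc} just before the empty face. By Lemmas \ref{type} and \ref{compare}, both images are isomorphic to $H^j(J^\emptyset)$.
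\end{proof}

\subsection{The Hilbert function}

For $S\subseteq[d]$, put $q_S(s)=|S_{>s}|-2$ and let $I_S$ be a $q_S$-truncation.

\begin{lemma}\label{stalks}
For $-1\le b\le q_S(s)$, we have $\dim H^b((I_S/R)_\sigma)=\beta^b_{S/\sigma}(\lk\sigma)$. Hence the stalk of $I_S$ at $\sigma$ has Euler characteristic $\chi_S(\sigma)$.
\end{lemma}

\begin{proof}
Let $F$ be the diagram reached just before $\sigma$ is visited. Then $J_\tau=F_{\sigma\cup\tau}$ defines a diagram for $\lk\sigma$, and $J^\tau=F^{\sigma\cup\tau}$. It satisfies (\ref{axioms}) at nonempty faces with $q=q_{S/\sigma}$, and its stalk at $\emptyset$ is quasi-isomorphic to that of $\field[\lk\sigma]$.

Let $T$ consist of the $b+1$ largest elements of $S/\sigma$, and let $t$ be the next largest. Then $q(u)=|T_{>u}|-2$ for $u\ge t$, and $q(u)\ge b$ for $u<t$. Lemma \ref{compare}, applied to $\Phi_{T\cup\{t\}}\to\Phi_T$, gives $E_\sigma^{b+1}=H^{b+1}(J^\emptyset)\cong H(\lk\sigma;T,t)$.
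\end{proof}

\begin{remark}\label{meaning}
If $\lk\sigma$ is Cohen--Macaulay of dimension $d-s-1$, then nothing is killed at $\sigma$ or at any face containing it, and $\chi_S(\sigma)=1$. For a Buchsbaum complex only the empty face gives a correction, and $\beta_S^b$ is the ordinary reduced Betti number, as in Schenzel's formula.

Suppose next that $\Delta$ is a normal pseudomanifold and $|S|\ge2$. Replace the two largest elements of $S$ by $d$ and $d-1$ to obtain $S^+$. The functions $q_S$ and $q_{S^+}$ differ only when $s$ is at least the second largest element of $S$. In that range both are at most $\min(0,d-s-2)$, so by normality nothing is killed there. Hence $\beta_S^b=\beta_{S^+}^b$. Theorem \ref{GM} now gives
\[
\beta_S^b(\Delta)=\dim\widetilde{IH}{}^{\,p}_b(\Delta),\qquad\text{where }p_c=c-\max\big(2,|S_{>d-c}|\big).
\]
The same applies to links, and $\beta^{-1}_S$ vanishes by purity. So every term in the sum (\ref{chi}) is a classical intersection Betti number.
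\end{remark}

The first assertion of Theorem \ref{HilbThm} is the case $i=0$ of the following result, which determines all graded Betti numbers of $R$ over $\field[\xi]$.

\begin{theorem}\label{koszul}
Let $\Delta$ be any $(d-1)$-dimensional complex, let $m=m(S)$, and let $0\le i\le|S|$. If $T$ is obtained from $S$ by deleting its $i$ largest elements, then
\[
\sum_{a=0}^i(-1)^a\dim_\field H^{-a}(\xi;R)_m=\sum_{\sigma\in\Delta}\kappa_{|\sigma|}(m)\,\chi_T(\sigma).
\]
\end{theorem}

\begin{proof}
Put $j=|S|$, and note that $q_T=\max(q_S-i,-2)$. The stalk of $I_T/R$ is acyclic wherever $q_T=-2$. So the stalk contributions to $\Psi_S(I_T/R)$ lie in degrees at most $q_S(s)-i+|S_{\le s}|=j-i-2$. It follows that $\Psi_S(R)$ and $\Psi_S(I_T)$ have the same cohomology in degrees at least $j-i$.

The costalk contributions to $\Psi_S(I_T)$ lie in degrees at least $q_T(s)+2+|S_{\le s}|\ge j-i$, so $\Psi_S(I_T)$ has no other cohomology. The left side of the formula is therefore $(-1)^j$ times the Euler characteristic of $\Psi_S(I_T)$. The Euler characteristic of $\Psi_S(\field[\sigma]^\circ)$ is $(-1)^j\kappa_s(m)$, and Lemmas \ref{filt}(a) and \ref{stalks} finish the proof.
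\end{proof}

\subsection{The Gorenstein quotient}

\begin{proof}[Proof of the second assertion of Theorem \ref{HilbThm}]
Put $j=|S|$ and $I=I_{S^\sharp}$. For a face $\sigma$, write $e=|S_{>s}|$. Then
\[
q_{S^\sharp}(s)=\min(e-1,\ d-s-2)\ \ge\ e-2.
\]
The stalk contributions to $\Psi_S(I/R)$ lie in degrees at most $j-1$, and the costalk contributions to $\Psi_S(I)$ lie in degrees at least $j$. Hence $\Psi_S(I)$ has cohomology only in degree $j$, and $H^j\Psi_S(R)\to H^j\Psi_S(I)$ is surjective. As in the previous proof,
\[
\dim H^j\Psi_S(I)=\sum_{\sigma\in\Delta}\kappa_{|\sigma|}(m)\chi_{S^\sharp}(\sigma).
\]

All classes killed in forming $I$ have degree less than $d-s$, so $R\to\omega$ extends to $I\to\omega$. The degree $m$ part of the Gorenstein quotient is the image of $H^j\Psi_S(R)$ in $H^j\Psi_S(\omega)$. It thus remains to show that $H^j\Psi_S(I)\to H^j\Psi_S(\omega)$ is injective.

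Let $Z$ be the cone of $I\to\omega$. By Lemma \ref{filt}(b), it suffices to prove that $H^{e-1}(Z^\sigma)=0$ for every face. If $e<d-s$, this follows from $H^{e-1}(\omega^\sigma)=0$ and $H^e(I^\sigma)=0$. Suppose that $e=d-s$. By (\ref{cone}) and (\ref{axioms}), each $Z_\tau$ has cohomology only in degrees at most $d-|\tau|-2$. So $Z^\sigma$ has cohomology only in degrees at most $d-s-2=e-2$.
\end{proof}

The only property of $\xi$ used in this section is that $\deg\xi_i=2^{i-1}$ and that $\xi_1,\ldots,\xi_{|\sigma|}$ is a system of parameters for each $\field[\sigma]$. The results hold for every sequence with this property.

\begin{example}
Let $\Delta$ be any triangulation of the suspension of the torus, so that $d=4$. Then $(\Sigma_2)_{12}\cong\field^2$ is dual to $IH_1$ in the zero perversity, even though $H_1(\Delta)=0$. The top perversity gives $(\Sigma_1)_{12}=0$ and $(\Sigma_2)_{13}\cong H^2(\Delta)\cong\field^2$. In Theorem \ref{HilbThm}, $\chi_S(\sigma)=-1$ if $S\supseteq\{2,3,4\}$ and $\sigma$ is empty or a singular vertex, and $\chi_S(\sigma)=1$ otherwise.
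\end{example}

\section{An enumerative theorem}\label{enum}

We now prove Theorem \ref{GLBT}. Let $\Delta$ be a normal pseudomanifold, fix $2\le r\le d/2$, and take $\field$, $\Theta=(\theta_1,\ldots,\theta_d)$, and $\ell$ as in Theorem \ref{Lef}. Put $W=H^0(\Theta;\omega)$. By (\ref{duality}), $W_a$ is the space of functionals on $(R/\Theta R)_{d-a}$, and $R\mu\subseteq W$ is the Gorenstein quotient.

Let $y$ be $\Theta$ or $(\Theta,\ell)$, of length $\nu$. Then $H^*(y;\field[\sigma]^\circ)$ is annihilated by $\mideal$, and
\begin{equation}\label{open}
\dim H^i(y;\field[\sigma]^\circ)_a=\begin{cases}\binom{\nu-s}{a-s}&i=s-a,\\0&\text{otherwise.}\end{cases}
\end{equation}

\subsection{The inequalities}

For each face with $s\le r-2$, choose a complement $U_\sigma$ to the kernel of the cap product on $H^{r-1-s}(\lk\sigma)=H^{r-s}(R^\sigma)$. Let $F$ be the cone of $\bigoplus_\sigma U_\sigma\otimes P_\sigma\to R$, and extend $R\to\omega$ to $F$. The quotient $\Gamma=F/R$ is quasi-isomorphic to the direct sum of the modules $U_\sigma\otimes\field[\sigma]^\circ$, placed in degrees $r-1-s$. By (\ref{open}), $H^i(y;\Gamma)_r=0$ unless $i=-1$.

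Let $N\supseteq R_{r-1}\mu$ be the image of $H^0(\Theta;F)_{r-1}$ in $W_{r-1}$.

\begin{lemma}\label{inj}
For every vertex $v$, we have $x_vN=x_vR_{r-1}\mu$. Multiplication by $\ell$ is injective on $N$.
\end{lemma}

\begin{proof}
Multiplication by $x_v$ maps $F$ into the subdiagram $F^{(v)}$ that retains the stalks at sets containing $v$. The quotient $F^{(v)}/x_vR$ is quasi-isomorphic to a direct summand of $\Gamma$. So $H^0(\Theta;x_vR)_r\to H^0(\Theta;F^{(v)})_r$ is surjective, which gives the first claim.

Use $\theta_d$ to eliminate $x_v$. This identifies $\field[\st v]/(\Theta)$ with $\field[\lk v]/(\Theta')$ and sends $\ell$ to a form $\ell'$, where $\Theta'$ has length $d-1$. The coefficients of $\Theta'$ and $\ell'$ are again algebraically independent. The module $Rx_v\mu$ is the Gorenstein quotient of this ring. Since $2(r-1)<d-1$, Theorem \ref{Lef} for $\lk v$ shows that $\ell$ is injective on $x_vR_{r-1}\mu$. So if $n\in N$ and $\ell n=0$, then $x_vn=0$ for all $v$. As $n$ is a functional on forms of positive degree, $n=0$.
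\end{proof}

\begin{proof}[Proof of Theorem \ref{GLBT}(a) and (b)]
Abbreviate $\mathcal H^i(\,\cdot\,)=H^i(\Theta,\ell;\,\cdot\,)_r$, and let $Z$ be the cone of $F\to\omega$. By (\ref{duality}), $\mathcal H^i(\omega)=0$ for $i\le-2$, and $H^{-1}(\Theta;\omega)=0$. The long exact sequence for adjoining $\ell$ then identifies $\mathcal H^{-1}(\omega)$ with the kernel of $\ell$ on $W_{r-1}$. Under this identification the image of $\mathcal H^{-1}(F)$ lies in $N$, so it is zero by Lemma \ref{inj}. Consequently,
\[
\mathcal H^i(F)\cong\mathcal H^{i-1}(Z)\quad\text{for }i\le-1.
\]
Also $\mathcal H^i(F)=0$ for $i>0$. Computing the Euler characteristic of $\mathcal H^*(F)$ from those of $R$ and $\Gamma$ gives
\begin{equation}\label{euler}
\dim\mathcal H^0(F)=g_r-\sum_\sigma\binom{d+1-s}{r-s}\gamma_{r-1-s}(\sigma)+\sum_{i\le-2}(-1)^i\dim\mathcal H^i(Z).
\end{equation}

The cohomology of $F_\sigma$ is $\field$ in degree $0$, together with $U_\sigma$ in degree $r-1-s$ when $s\le r-2$. By naturality of the connecting map of the surjection $F^\sigma\to F_\sigma$, the map $U_\sigma\to H^{r-1-s}(\omega_\sigma)$ is the one induced by $R\to\omega$ on the cohomology of $\lk\sigma$. This is the cap product with the fundamental class. Thus $H^*(F_\sigma)\to H^*(\omega_\sigma)$ is injective, with cokernel $H^*(Z_\sigma)$. In particular, $H^b(Z_\sigma)$ is zero for $b\le0$ and has dimension $\alpha_b(\sigma)$ for $1\le b\le r-2-s$.

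In the spectral sequence of Lemma \ref{filt}(a) for $\mathcal H^*(Z)$, the space $H^b(Z_\sigma)$ occurs $\binom{d+1-s}{r-s}$ times, in total degree $b+s-r$. Hence
\begin{equation}\label{morse}
\sum_{i\le-2}(-1)^i\dim\mathcal H^i(Z)\le\sum_\sigma\binom{d+1-s}{r-s}\sum_{b=1}^{r-2-s}(-1)^{r-s-b}\alpha_b(\sigma),
\end{equation}
and the difference is the total rank of the differentials from degree $-2$ to degree $-1$. Combining (\ref{euler}) and (\ref{morse}), we obtain
\begin{equation}\label{main}
\tilde g_r\ge\dim\mathcal H^0(F).
\end{equation}
This proves (a).

Suppose that the singularities are isolated. Then $Z_\sigma$ is acyclic for $s\ge2$. A differential into degree $-1$ must therefore end in copies of the spaces $H^{r-2}(Z_v)$ for vertices $v$. These vanish by Poincar\'e duality for $\lk v$, so (\ref{main}) is an equality. Now $\mathcal H^0(F)$ is the quotient of $(R/(\Theta,\ell)R)_r$ by the image of $\mathcal H^{-1}(\Gamma)$, and this image is annihilated by $\mideal$. The sum of these images over $2\le r\le d/2$ is therefore an ideal of $R/(\Theta,\ell)R$. The Hilbert function of the quotient begins $1,g_1,\tilde g_2,\ldots,\tilde g_{\lfloor d/2\rfloor}$, which proves (b).
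\end{proof}

\subsection{The case of equality}

We will recover the facets of a filling of $\Delta$ as joint eigenvectors of commuting operators. This device is familiar from apolarity (see \cite{IK}). The comparison with a canonical module in the last step follows an idea of Murai and Nevo (\cite{MN1}).

\begin{proof}[Proof of Theorem \ref{GLBT}(c)]
An $(r-1)$-stacked homology manifold has $\tilde g_r=0$ by \cite[Theorem 3.1 and Proposition 5.2]{MN2}. Now let $\Delta$ be any normal pseudomanifold with $\tilde g_r=0$. By (\ref{main}), $\mathcal H^0(F)=0$. So $\ell$ maps $H^0(\Theta;F)_{r-1}$ onto $H^0(\Theta;F)_r$, which is a quotient of $R_r$. With Lemma \ref{inj}, this shows that
\begin{equation}\label{bij}
\ell:N\to R_r\mu\quad\text{is a bijection.}
\end{equation}

\smallskip\noindent\emph{Step 1: the candidate faces.} Fix a vertex $v$. For a diagram $G$, let $G_{[v]}$ be the diagram $\sigma\mapsto G_{\sigma\cup\{v\}}$, which receives a natural map from $G$. This exact operation takes $R$ to $\field[\st v]$. It takes $\field[\sigma]^\circ$ to $x_{\sigma\smallsetminus\{v\}}\field[\sigma]$ if $v\in\sigma$, and to zero otherwise. Hence $\mathcal H^i(\Gamma_{[v]})=0$ unless $i=-2$, and so $\mathcal H^0(R_{[v]})\cong\mathcal H^0(F_{[v]})$. The surjection from $\mathcal H^0(R)$ onto this space factors through $\mathcal H^0(F)=0$. Therefore
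\begin{equation}\label{star}
\big(\field[\st v]/(\Theta,\ell)\big)_r=0.
\end{equation}

Let $\hat\Delta$ consist of the sets $U\subseteq V$ all of whose subsets of size at most $d-r+1$ belong to $\Delta$. If $v\in U\in\hat\Delta$, then every $r$-subset of $U$ lies in $\st v$. So (\ref{star}) gives $(\field[U]/(\Theta,\ell))_r=0$, which forces $|U|\le d+1$.

\smallskip\noindent\emph{Step 2: commuting operators.} For a linear form $u$, Lemma \ref{inj} and (\ref{bij}) allow us to define $T_u:N\to N$ by $\ell T_un=un$. By Theorem \ref{Lef}, the pairing $\langle a\mu,a'\mu\rangle=\mu(\ell^{d-2r}aa')$ on $R_r\mu$ is nondegenerate.

Given $n,n'\in N$ and vertices $v,w$, write $x_wn=x_wa\mu$ and $x_wn'=x_wa'\mu$ with $a,a'\in R_{r-1}$. Then
\[
\langle x_vn,x_wn'\rangle=n(\ell^{d-2r}x_vx_wa')=\mu(\ell^{d-2r}x_vx_waa'),
\]
and the same calculation gives this value for $\langle x_wn,x_vn'\rangle$. So $\langle un,u'n'\rangle$ is symmetric in the linear forms $u$ and $u'$. Taking $u'=\ell$ shows that each $T_u$ is self-adjoint for the nondegenerate form $(n,n')=\langle\ell n,\ell n'\rangle$. Then $(T_{u'}T_un,n')=\langle un,u'n'\rangle$ is symmetric in $u$ and $u'$, so the operators commute.

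We obtain an action $f\mapsto f(T)$ of $A$ on $N$ in which $\Theta$ acts as zero and $\ell$ acts as the identity. Put $\varepsilon(n)=n(\ell^{d-r+1})$. Repeated use of $n(x_vf)=(T_{x_v}n)(\ell f)$ gives
\begin{equation}\label{eval}
n(f)=\varepsilon(f(T)n)\qquad\text{for }f\in A_{d-r+1}.
\end{equation}
If $\sigma\notin\Delta$ and $s\le d-r+1$, then (\ref{eval}) yields
\[
(x_\sigma(T)n)(f)=(f(T)n)(x_\sigma\ell^{d-r+1-s})=0.
\]
Thus the action factors through $\field[\hat\Delta]/(\Theta,\ell-1)$.

\smallskip\noindent\emph{Step 3: the filling.} A nonzero solution of $\Theta=0$ has at least $d+1$ nonzero coordinates. By Step 1, the ring $\field[\hat\Delta]/(\Theta,\ell-1)$ therefore has one point $z_U$ for each $U\in\hat\Delta$ of size $d+1$, and $z_U$ has support $U$. Such a set $U$ is a facet of $\hat\Delta$, so near $z_U$ the ring is cut out of $\field[U]$ by $d+1$ independent linear equations. The ring is thus a product of copies of $\field$.

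It follows that $N$ is a sum of joint eigenspaces. By (\ref{eval}), each nonzero eigenspace is spanned by evaluation at the corresponding point $z_U$. Let $B\subseteq\hat\Delta$ be the complex generated by the sets $U$ that occur.

Put $n_0=\ell^{r-1}\mu$. Replacing factors $\ell$ by variables one at a time shows that $a(T)n_0=a\mu$ for $a\in A_{r-1}$. Hence $\ell\,a(T)n_0=a\mu$ for $a\in A_r$, and by (\ref{bij}) the element $n_0$ generates $N$ under the action. So $n_0$ has a nonzero component in each eigenspace. By (\ref{eval}),
\begin{equation}\label{sum}
\mu(f)=\varepsilon(f(T)n_0)=\sum_Uc_Uf(z_U)\qquad\text{for }f\in A_d,
\end{equation}
where $U$ runs over the facets of $B$ and every $c_U$ is nonzero.

For a $d$-set $G$, let $[G]$ be the corresponding maximal minor of the coefficient matrix of $\Theta$. The number $[G]\mu(x_G)$ is the same nonzero constant for all facets $G$ of $\Delta$ (see \cite[Section 2.4]{KX}), and it is zero if $G\notin\Delta$. By Cramer's rule, $z_U$ is proportional to $([U\smallsetminus\{v\}])_{v\in U}$. So $[G]x_G(z_U)$ is the same nonzero constant for all $G\subset U$, and it is zero otherwise. Taking $f=x_G$ in (\ref{sum}) now shows that
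\begin{equation}\label{boundary}
\partial\Big(\sum_Uc'_U\,U\Big)=\sum_{G\text{ a facet of }\Delta}G
\end{equation}
for some nonzero scalars $c'_U$. Apply to the coefficients an $\FF_2$-linear map $\field\to\FF_2$ that sends $1$ to $1$. The support of the resulting chain generates the complex required in the first assertion of (c).

\smallskip\noindent\emph{Step 4: manifolds.} Assume that $\Delta$ is a homology manifold. Fix a vertex $v$, and put $L=\lk_\Delta v$ and $D=\lk_Bv$. Then $L\subseteq D$, and these complexes have the same faces of size at most $r$. Since $L$ is a homology sphere, Lemma \ref{inj} shows that the number of facets of $D$ is
\[
\operatorname{rank}T_{x_v}=\dim x_vR_{r-1}\mu=h_{r-1}(L).
\]

Let $\Theta',\ell'$ be as in the proof of Lemma \ref{inj}. They form a linear system of parameters for $\field[D]$. The quotient $\field[D]/(\Theta',\ell')$ agrees with $\field[L]/(\Theta',\ell')$ in degrees at most $r$. By (\ref{star}) and Theorem \ref{Lef}, its Hilbert series is $g(\lambda)=\sum_{i<r}g_i(L)\lambda^i$. Its length $h_{r-1}(L)$ equals the multiplicity of $\field[D]$, so $\field[D]$ is Cohen--Macaulay with $h$-polynomial $g(\lambda)$.

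The same two results give $g_i(L)=0$ for $r\le i\le d/2$. By the Dehn--Sommerville relations, $\field[L]$ then has Hilbert series $(g(\lambda)-\lambda^dg(1/\lambda))/(1-\lambda)^d$. So the kernel $Q$ of $\field[D]\to\field[L]$ has Hilbert series $\lambda^dg(1/\lambda)/(1-\lambda)^d$. This is also the Hilbert series of the canonical module
\[
\Omega=\operatorname{Ker}\Big(\bigoplus_{\tau\in D,\,|\tau|=d}\field[\tau]\to\bigoplus_{\rho\in D,\,|\rho|=d-1}\field[\rho]\Big).
\]
By (\ref{boundary}), the assignment $f\mapsto(c'_{\tau\cup\{v\}}f|_\tau)_\tau$ maps $Q$ into $\Omega$. It is injective because all coefficients are nonzero, so it is a multigraded isomorphism.

Comparing squarefree degrees, we find that $\tilde H_{d-1-|\sigma|}(\lk_D\sigma)$ is zero for $\sigma\in L$ and is one-dimensional for $\sigma\in D\smallsetminus L$. The lower homology vanishes by Reisner's criterion. Since $v$ was arbitrary, $B$ is a homology manifold with boundary $\Delta$. As $B\subseteq\hat\Delta$, the manifold $\Delta$ is $(r-1)$-stacked.
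\end{proof}

\begin{example}
Equality also occurs with singular sets of positive dimension. Let $3\le r\le d/2$, and let $M$ be a connected $1$-stacked manifold of dimension $d-r+1$ with first Betti number $\beta>0$. Then $g_i(M)=(-1)^i\binom{d-r+3}{i}\beta$ for $2\le i\le r$ (see \cite[Section 3]{MN2}). Let $\Delta$ be the join of $M$ with the boundary $X$ of the $(r-2)$-dimensional cross-polytope. The singular set of $\Delta$ is $X$, and $g_r(\Delta)$ is the coefficient of $\lambda^r$ in $\beta(1+\lambda)^{r-2}(1-\lambda)^{d-r+3}$. That is,
\[
g_r(\Delta)=\beta\sum_{\sigma\in X}(-1)^{r-s}\binom{d+1-s}{r-s}.
\]
A facet $\sigma$ of $X$ has link $M$, so $\gamma_1(\sigma)=\beta$. Any other face of $X$ has an iterated suspension of $M$ as its link. For such a face $\gamma_{r-1-s}(\sigma)=0$ and $\alpha_1(\sigma)=\beta$, and the remaining terms in the definition of $\tilde g_r$ vanish. Hence $\tilde g_r(\Delta)=0$.
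\end{example}

\section{Comments}\label{comments}

Theorem \ref{IHThm} extracts intersection homology from the action of generic linear forms on the face ring. Algebraic shifting retains only a generic initial ideal, and we have not shown that this smaller amount of information is enough. The strictest reading of Kalai's problem therefore remains.

\begin{question}
Do two normal pseudomanifolds with the same algebraically shifted complex have the same intersection Betti numbers?
\end{question}

For singular sets of positive dimension, our proof does not show that (\ref{morse}) is an equality. The numbers $\dim\mathcal H^0(F)$ in (\ref{main}) still form an $M$-sequence, but they are then described in terms of ranks of generic matrices. Parameters of growing degrees remove this dependence in Theorem \ref{HilbThm}, which suggests a second question.

\begin{question}
Does the Gorenstein quotient of $R/\xi R$ have a unimodal Hilbert function for every orientable normal pseudomanifold?
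\end{question}

By Theorem \ref{HilbThm}, a positive answer would give explicit linear inequalities between the face numbers and the intersection Betti numbers of links, in all perversities.

\end{document}
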